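\documentclass[10pt]{amsart}

\usepackage{amsmath,amssymb,amsthm}
\usepackage[hmargin=3cm,vmargin=3.5cm]{geometry}
\usepackage{hyperref}

\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{mtheorem}{Theorem}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\renewcommand{\theenumi}{\roman{enumi}}

\newcommand{\A}{\mathbb{A}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Qbar}{\overline{\Q}}
\newcommand{\Qab}{\Q^{\mathrm{ab}}}
\newcommand{\fH}{\mathfrak{H}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\bA}{\overline{\mathcal{A}}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cZ}{\mathcal{Z}}
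\newcommand{\GL}{\mathrm{GL}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\GSp}{\mathrm{GSp}}
\newcommand{\Sh}{\mathrm{Sh}}
\newcommand{\bSh}{\overline{\mathrm{Sh}}}
\newcommand{\Sym}{\mathrm{Sym}}
\newcommand{\fin}{\mathrm{fin}}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\CH}{CH}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\Frob}{Frob}
\newcommand{\tc}[2]{\theta\!\left[\begin{smallmatrix}#1\\#2\end{smallmatrix}\right]}
\newcommand{\smat}[4]{\left(\begin{smallmatrix}#1&#2\\#3&#4\end{smallmatrix}\right)}

\begin{document}

\title{Algebraic cycles and the tensor product lifting to $\GSp_4$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $g$ be the newform $\eta(4t)^6$ of weight three. We prove that the functorial lifting $f\mapsto f\boxtimes g$ from $\GL_2$ to $\GSp_4$ is induced by an algebraic cycle defined over $\Q$, for every newform $f$ of weight two, of any level and character, that does not have complex multiplication by $\Q(i)$. The cycle splits off a motive with Hodge numbers $(1,1,1,1)$ from the third cohomology of a Siegel modular threefold. All of these cycles are derived from a single quartic relation among six theta constants of genus three.
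\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

When two cohomological automorphic representations are related by Langlands functoriality, the Galois representations that they cut out in the cohomology of Shimura varieties are related as well. The Tate conjecture then predicts an algebraic correspondence. Ichino and Prasanna \cite{ip} asked whether such correspondences can be shown to exist once one leaves $H^1$, where Faltings' theorem applies. They regarded this as open in the simplest cases, and in place of a cycle they constructed a Hodge class, for the Jacquet-Langlands correspondence. In this article we construct the cycles themselves for a different instance of functoriality: the tensor product with a fixed dihedral form, which lifts forms of weight two on $\GL_2$ to $H^3$ of Siegel modular threefolds.

\subsection{The main theorem}

Fix embeddings of $\Qbar$ in $\CC$ and in $\Qbar_\ell$. Betti cohomology has coefficients in $\Qbar$, extended to $\CC$ when we speak of differential forms, and is compared with $\ell$-adic cohomology through these embeddings. Frobenius elements are geometric. Put $E=\Q(i)$.

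Let $g(t)=\eta(4t)^6$. This is a newform of weight three and level $16$, namely the theta series of $\psi^2$, where $\psi$ is the Hecke character of $E$ attached to the curve $y^2=x^3-x$. Let $S/\Q$ be the Fermat quartic surface, $\omega_S$ a non-zero holomorphic $2$-form on it, and $T\subset H^2(S)$ the orthogonal complement of the divisor classes. Then $T$ has dimension two and affords the Galois representation $\rho_g$ (see \cite{psd}).

Let $f$ be a newform of weight two, level $N$ and arbitrary character, and put $\omega_f=f(t)\,dt$. Let $V_f\subset H^1(X_1(N))$ be the two dimensional Hecke eigenspace of $f$. We use the model of $X_1(N)$ over $\Q$ for which $\Frob_p$ has trace $a_p(f)$ on $V_f$, and write $\rho_f$ for this representation. Since $\rho_f$ is symplectic and $\rho_g$ is orthogonal, $\rho_f\otimes\rho_g$ takes values in $\GSp_4$. The Hodge types of $V_f\otimes T$ are
\[
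 (3,0),\quad (2,1),\quad (1,2),\quad (0,3),
\]
so the lift $f\boxtimes g$ should be a Siegel modular form of genus two and weight three.

For $M\ge 3$, let $\Sh_M$ be the Shimura variety over $\Q$ attached to $\GSp_4$ and its principal congruence subgroup of level $M$, and let $\bSh_M$ be a smooth projective toroidal compactification. For a cuspidal automorphic representation $\Pi$ of $\GSp_4(\A)$, we write $H^3(\Sh_M)[\Pi_\fin]$ for the $\Pi_\fin$-isotypic subspace for the Hecke algebra of level $M$.

\begin{mtheorem}
\label{thm:main}
Suppose that $f$ does not have complex multiplication by $E$. Then there exist an integer $M\ge 3$, a unitary cuspidal automorphic representation $\Pi$ of $\GSp_4(\A)$ generated by a holomorphic Siegel cusp form of weight three, and a cycle
\[
 \cZ\in \CH^3\bigl(X_1(N)\times S\times\bSh_M\bigr)\otimes\Qbar,
\]
defined over $\Q$, with the following properties.
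\begin{enumerate}
\item $\Pi$ is a lift of $f\boxtimes g$: for almost all $p$,
\[
 L_p(s-\tfrac32,\Pi,\mathrm{spin})=L_p(s,\rho_f\otimes\rho_g).
\]
\item The composite
\[
 V_f\otimes T\xrightarrow{\ \cZ_*\ }H^3(\bSh_M)\longrightarrow H^3(\Sh_M)
\]
is injective, with image in $H^3(\Sh_M)[\Pi_\fin]$. In particular, $\cZ_*(\omega_f\otimes\omega_S)$ is a non-zero Siegel cusp form of type $\Pi$.
\item The map $\cZ_*:V_f\otimes T\to H^3(\bSh_M)$ has a left inverse induced by an algebraic cycle defined over $\Q$.
\end{enumerate}
\end{mtheorem}

The theorem is unconditional. Being algebraic, $\cZ$ respects the Hodge, de Rham, $\ell$-adic and crystalline structures all at once. By (iii), the tensor product of the Grothendieck motives of $f$ and $g$ is a direct summand of the motive of $\bSh_M$. The existence of $\Pi$ could be obtained from \cite{ramakrishnan} and the classification of automorphic forms on $\GSp_4$ \cite{gee-taibi}, but we use neither; the cycle produces it. By the modularity of elliptic curves \cite{bcdt}, we get an analog in dimension three of the modular parametrization.

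\begin{cor}
\label{cor:elliptic}
Let $A/\Q$ be an elliptic curve without complex multiplication by $E$. Then there is an algebraic correspondence between $A\times S$ and a Siegel modular threefold that carries the holomorphic $3$-form of $A\times S$ to a non-zero Siegel cusp form.
\end{cor}

\begin{rem}
The cycle $\cZ$ cannot be assembled from sub-Shimura varieties of $\Sh_M$ and divisors. Indeed, a cycle whose projection to $\bSh_M$ has dimension less than three cannot produce a non-zero class of type $(3,0)$. Also, since $H^1(\bSh_M)=0$, a product of divisor classes on $X_1(N)\times S\times\bSh_M$ has no K\"unneth component involving $H^3(\bSh_M)$. The need for cycles of a different origin is stressed in the introduction of \cite{ip}.
\end{rem}

\begin{rem}
We compare Theorem \ref{thm:main} with earlier work. The closest result for a family of forms is due to Sweeting \cite{sweeting}, and concerns Yoshida lifts (see also \cite{lemma}). She shows that a sub-Shimura variety of $\GSp_4\times\GL_2$ accounts for the Tate classes attached to the generic members of the packets, and for the other members she constructs Hodge classes using $\GSp_6$. For constant coefficients, the part of $H^3$ in question there has type $(2,1)+(1,2)$.

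Correspondences that act non-trivially on holomorphic forms of top degree have been found for individual varieties of small level, from their equations. For Siegel threefolds, see van Geemen-Nygaard \cite{vgn} and Okazaki-Yamauchi \cite{oy}, where Fermat quartics already appear; for Hilbert modular surfaces, see Logan \cite{logan}. The computation of \S\ref{ss:example} is of this kind. The point of Theorem \ref{thm:main} is that it applies in all levels, and to forms without complex multiplication. We do not know of an earlier result of this type for a lift with $h^{3,0}\neq0$. In positive characteristic there are other sources of cycles (see \cite{xiao-zhu}, \cite{vhs}), which play no role here.
\end{rem}

\subsection{Outline of the proof}

As in \cite{ip} and \cite{sweeting}, we map the product of two Shimura varieties to a larger one, and restrict a class of small degree. The difference is that our class is not constructed as a theta lift. It is pulled back from a Fermat variety, so it is algebraic from the start, and the work lies in finding out what it does to automorphic forms.

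\subsubsection{One cycle in genus three}

Six theta constants of genus three satisfy the equation of the Fermat quartic fourfold $W$. The fourfold contains cones over $S$, and these carry $\omega_S$ to a class $\beta\in H^{3,1}(W)$. Pulling back $\beta$ gives a class $\xi$ of type $(3,1)$ on the Siegel modular sixfold of level $8$.

\subsubsection{Restriction}

Let $\fH_n$ be the Siegel upper half space of genus $n$. We restrict $\xi$ to translates of $\fH_2\times\fH_1\subset\fH_3$ under $\Sp_6(\Q)$. The translates that we use are indexed by $s\in\Q^2\times\Q^2$, and they have unbounded level. Pairing the restriction with a cusp form $h$ of weight two on $\fH_1$ gives a Siegel cusp form $F_s(h)$ of weight three on $\fH_2$. For $s=0$ and one particular $h$, it can be computed from the inductive structure of Fermat varieties found by Shioda and Katsura \cite{shioda-katsura}.

\subsubsection{A Fourier coefficient}

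Write $e(x)=e^{2\pi ix}$, and let $a_s(h)$ be the coefficient of $e(\tr(\tau)/8)$ in the Fourier expansion of $F_s(h)$. To $s$ we attach in \eqref{eq:theta-s} a theta series $\theta_s$ of weight one for the sum of two squares. The key step is the following formula, in which $\langle\cdot,\cdot\rangle$ is the Petersson product, normalized to be independent of the level.

\begin{mtheorem}
\label{thm:formula}
There is a constant $c\neq0$ such that
\[
 a_s(h)=c\cdot\langle h\,\theta_s,\eta^6\rangle
\]
for all $s\in\Q^2\times\Q^2$ and all cusp forms $h$ of weight two on congruence subgroups of $\SL_2(\Z)$.
\end{mtheorem}

The reason is that one Fourier-Jacobi coefficient of $\xi$ controls all the $a_s(h)$, and its transformation law leaves only one possibility up to a scalar. The example shows that the scalar is non-zero. Restricting a kernel from $\fH_{m+n}$ to $\fH_m\times\fH_n$ is the idea behind Ikeda's construction of Miyawaki lifts \cite{ikeda}, and Atobe \cite{atobe} studied those lifts through Fourier-Jacobi coefficients. We never need to identify the automorphic representation generated by $\xi$.

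\subsubsection{Non-vanishing}

We then show that the triple product in Theorem \ref{thm:formula} is non-zero for some $s$ and some translate $h$ of $f$. Since $\theta_s$ and $\eta^6$ are theta series for the same field $E$, a seesaw reduces this to the simultaneous non-vanishing of two toric periods. We prove that in the anticyclotomic $\Z_5$-extension of $E$, by averaging over Galois conjugates in the manner of Rohrlich \cite{rohrlich} and Hida \cite{hida}.

\subsubsection{Galois representations}

Finally, the irreducibility of $\rho_f\otimes\rho_g$ turns non-vanishing into injectivity, and the congruence relation identifies the Hecke eigenvalues of the image.

\subsection{Extensions and generalizations}

We do not prove that the Jacquet-Langlands classes of \cite{ip} are algebraic, and we do not treat other dihedral forms $g$ or forms $f$ of higher weight. Nor do we decide which members of the $L$-packet of $f\boxtimes g$ are reached. The form $g$ is dictated by the quartic relation of Lemma \ref{lem:six}. To run the argument for another kernel, one would need to prove its algebraicity at one level, as that relation does here.

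\section{Fermat varieties}
\label{sec:fermat}

The varieties and cycles in this section and the next are defined over $\Qab$.

\subsection{A class of type $(3,1)$}

Let $W\subset\PP^5$ be the smooth fourfold
\begin{equation}
\label{eq:W}
 (x_1^4-x_2^4)+(x_3^4-x_4^4)=x_5^4-x_6^4 .
\end{equation}
The group $D=\mu_4^6/\mu_4$ acts on $W$ by scaling the coordinates. Define a character of $D$ by
\[
 \chi_W(d)=d_1^2\,d_2\,d_3^2\,d_4\,d_5\,d_6 .
\]
We identify $S$ with the section $x_1=x_3=0$ of $W$. Note that $d^*\omega_S=d_2d_4d_5d_6\cdot\omega_S$.

For each of the four roots $\zeta$ of $\zeta^4=-1$, the section $x_3=\zeta x_1$ of $W$ is a cone over $S$. Let $R_\zeta\subset S\times W$ be the family of lines of this cone, and put
\[
 R=\sum_\zeta c_\zeta R_\zeta\in\CH^3(S\times W),\qquad c_\zeta=\zeta^2/i=\pm1 .
\]
Let $\beta=R_*\omega_S\in H^{3,1}(W)$.

\begin{lem}
\label{lem:beta}
The class $\beta$ is non-zero, and $d^*\beta=\chi_W(d)\beta$ for $d\in D$.
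\end{lem}

\begin{proof}
Multiplying $x_1$ or $x_3$ by $i$ fixes $S$ pointwise, and permutes the cones in a way that changes the sign of $c_\zeta$. Scaling the other coordinates preserves each cone. This gives the character.

Put $\beta_\zeta=R_{\zeta,*}\omega_S$ and $I=\int_S\omega_S\wedge\bar\omega_S\neq0$. Two distinct cones meet transversally along $S$, away from their vertices, so $\int_W\beta_\zeta\wedge\bar\beta_{\zeta'}=I$ for $\zeta\neq\zeta'$. The class $\sum_\zeta\beta_\zeta$ is invariant under $x_1\mapsto ix_1$. The quotient of $W$ by this automorphism is $\PP^4$, which has no class of type $(3,1)$, so $\sum_\zeta\beta_\zeta=0$. Hence $\int_W\beta_\zeta\wedge\bar\beta_\zeta=-3I$. As $\sum_\zeta c_\zeta=0$, we get $\int_W\beta\wedge\bar\beta_\zeta=-4c_\zeta I\neq0$.
\end{proof}

\subsection{The inductive structure}

We need a second description of $\beta$, which is a case of \cite{shioda-katsura}. Consider the affine curves
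\[
 B=\{u^4-v^4=1\}\subset\A^2,\qquad
 C=\{y_1^4+y_2^4=y_3^4,\ y_1y_2y_3\neq0\}\subset\PP^2,
\]
and the differentials
\[
 \alpha_k=u^kv\,d\log\frac uv=-\frac{u^{k-1}du}{v^3}\quad(k=1,2),\qquad
 \alpha_C=\frac{y_1y_2}{y_3^2}\,d\log\frac{y_1}{y_2}.
\]
These are holomorphic on the smooth completions of $B$ and $C$. Let $W_k\subset W$ be the divisor $x_{2k-1}^4=x_{2k}^4$, for $k=1,2,3$, and let $W^\circ$ be the complement of $W_1\cup W_2\cup W_3$. There is a finite surjective map
\[
 \varrho:B^3\times C\longrightarrow W^\circ,\qquad
 ((u_k,v_k)_k,y)\longmapsto(u_1y_1:v_1y_1:u_2y_2:v_2y_2:u_3y_3:v_3y_3).
\]

\begin{lem}
\label{lem:inductive}
In $H^4(B^3\times C,\CC)$, the class $\varrho^*\beta$ is a non-zero multiple of $\alpha_2\otimes\alpha_2\otimes\alpha_1\otimes\bar\alpha_C$.
\end{lem}

\begin{proof}
The group $\CC^\times$ acts on $W_k$, and on its intersections with the other $W_{k'}$, by scaling the pair $(x_{2k-1},x_{2k})$. So the element of $D$ that multiplies this pair by $i$ acts trivially on their homology. The value of $\chi_W$ on this element is $i^3$ or $i^2$. By Mayer-Vietoris, $\chi_W^{\pm1}$ does not occur in the homology of $W_1\cup W_2\cup W_3$. Thus $\beta$ remains non-zero on $W^\circ$, and $\varrho^*\beta\neq0$.

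The class $\varrho^*\beta$ is an eigenvector for the scalings by $\mu_4$ of the coordinates of each of the four curves. The exponents of the characters are $(2,1)$, $(2,1)$, $(1,1)$ and $(3,3,2)$. None is trivial, so $\varrho^*\beta$ lies in the tensor product of the corresponding eigenspaces of $H^1$. After removing finitely many points, each curve is an abelian \'etale cover of $\PP^1$ minus three points. Hence each of these eigenspaces has dimension at most one. They contain $\alpha_2$, $\alpha_2$, $\alpha_1$ and $\bar\alpha_C$ respectively.
\end{proof}

\section{Siegel modular varieties and the construction of the cycles}
\label{sec:construction}

\subsection{Setup}

For $M\ge3$, let $\Gamma_n(M)\subset\Sp_{2n}(\Z)$ be the principal congruence subgroup, and put $\cA_n(M)=\Gamma_n(M)\backslash\fH_n$. We use the same notation $\Gamma_n(2)$ in level two. The variety $\cA_n(M)$ has a canonical model over $\Q(\mu_M)$, and a smooth projective toroidal compactification $\bA_n(M)$ over that field, on which $\Sp_{2n}(\Z)$ acts \cite{faltings-chai}. The varieties $\Sh_M$ and $\bSh_M$ are $\cA_2(M)$ and $\bA_2(M)$, regarded as schemes over $\Q$. The holomorphic $3$-forms on $\bA_2(M)$ are the forms $F(\tau)\,d\tau$, where $F$ is a cusp form of weight three and $d\tau=d\tau_{11}\wedge d\tau_{12}\wedge d\tau_{22}$.

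For a rational map between smooth projective varieties, we define the pullback on cohomology by the closure of the graph. It is induced by an algebraic cycle, preserves Hodge types, and agrees with the usual pullback on the open set where the map is defined.

\subsection{Theta constants}

For $a,b\in\{0,1\}^n$ and $Z\in\fH_n$, put
\[
 \tc ab(Z)=\sum_{m\in\Z^n+a/2}e\bigl(\tfrac12{}^tmZm+\tfrac12{}^tmb\bigr).
\]
We recall from \cite[Chapter V]{igusa} that the ratios of the non-zero theta constants are invariant under $\Gamma_n(8)$, and are multiplied by fourth roots of unity under $\Gamma_n(2)$. By the $q$-expansion principle, they are rational functions on $\cA_n(8)$ over $\Qab$. In genus one, we also use
\[
 \vartheta_{ab}(z,t)=\sum_{m\in\Z+a/2}e\bigl(\tfrac12m^2t+m(z+\tfrac b2)\bigr),\qquad
 \vartheta_{ab}=\vartheta_{ab}(0,t),
\]
and Jacobi's identities
\begin{equation}
\label{eq:jacobi}
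 \vartheta_{01}^4+\vartheta_{10}^4=\vartheta_{00}^4,\qquad
 \vartheta_{00}\vartheta_{01}\vartheta_{10}=2\eta^3,\qquad
 d\log\frac{\vartheta_{10}}{\vartheta_{01}}=\frac{\pi i}4\,\vartheta_{00}^4\,dt .
\end{equation}
In genus three, put
\[
 x_1=\tc{1&0&0}{0&0&1},\quad x_2=\tc{1&0&0}{0&1&1},\quad
 x_3=\tc{0&1&1}{0&0&0},\quad x_4=\tc{0&1&1}{1&0&0},\quad
 x_5=\tc{1&1&0}{0&0&0},\quad x_6=\tc{1&1&0}{1&1&0}.
\]
The next lemma is one of Riemann's relations. We include a proof, since the choice of characteristics matters below.

\begin{lem}
\label{lem:six}
The functions $x_1,\dots,x_6$ on $\fH_3$ satisfy \eqref{eq:W}.
\end{lem}

\begin{proof}
For $c\in(\Z/2)^3$, let $\Theta_c(Z)=\tc c0(2Z)$. Multiplying out the series gives
\[
 \tc ab^2=\sum_c(-1)^{{}^tcb}\,\Theta_c\,\Theta_{c+a}.
\]
For $k=0,1$, write $(p_k,q_k,r_k,s_k)=(\Theta_{00k},\Theta_{10k},\Theta_{01k},\Theta_{11k})$. Then
\begin{align*}
 x_1^2,\ x_2^2&=2(p_0q_0-p_1q_1)\pm2(r_0s_0-r_1s_1),\\
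 x_3^2,\ x_4^2&=2(p_0r_1+p_1r_0)\pm2(q_0s_1+q_1s_0),\\
 x_5^2,\ x_6^2&=2(p_0s_0+p_1s_1)\pm2(q_0r_0+q_1r_1).
\end{align*}
So the lemma amounts to the polynomial identity
\[
 (p_0q_0-p_1q_1)(r_0s_0-r_1s_1)+(p_0r_1+p_1r_0)(q_0s_1+q_1s_0)
 =(p_0s_0+p_1s_1)(q_0r_0+q_1r_1).\qedhere
\]
\end{proof}

We obtain a rational map $\kappa=(x_1:\dots:x_6):\bA_3(8)\dashrightarrow W$, equivariant for a homomorphism $\Gamma_3(2)\to D$. We regard $\chi_W$ as a character of $\Gamma_3(2)$ through this homomorphism, and define
\[
 \xi=\kappa^*\beta\in H^{3,1}(\bA_3(8)).
\]
Then $\gamma^*\xi=\chi_W(\gamma)\xi$ for $\gamma\in\Gamma_3(2)$.

\subsection{Construction}
\label{ss:construction}

We write a point of $\fH_3$ as $\smat{\tau}{z}{{}^tz}{t}=(\tau,z,t)$, with $\tau\in\fH_2$, $z\in\CC^2$ and $t\in\fH_1$. For $s=(\lambda,\mu)\in\R^2\times\R^2$, there is a unipotent element $n_s\in\Sp_6(\R)$ acting by
\[
 n_s(\tau,z,t)=(\tau+t\,\lambda\,{}^t\lambda+\lambda\,{}^tz+z\,{}^t\lambda,\ z+t\lambda+\mu,\ t).
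\]
Now let $s$ be rational, and put $j_s(\tau,t)=n_s(\tau,0,t)$. For $M$ sufficiently divisible, $j_s$ induces a morphism
\[
 j_s:\cA_2(M)\times\cA_1(M)\longrightarrow\cA_3(8).
\]
It is defined over $\Qab$ by the functoriality of canonical models. Let
\[
 \xi_s=j_s^*\xi\in H^{3,1}(\bA_2(M)\times\bA_1(M)).
\]
Let $p_1,p_2$ be the projections and $d_M=[\SL_2(\Z):\Gamma_1(M)]$, where, as throughout, $\Gamma_1(M)$ is the principal congruence subgroup in genus one. For a cusp form $h$ of weight two on $\Gamma_1(M)$, the class $p_{1,*}(\xi_s\cup p_2^*(h\,dt))$ has type $(3,0)$. We may therefore define a Siegel cusp form $F_s(h)$ by
\begin{equation}
\label{eq:F}
 F_s(h)\,d\tau=d_M^{-1}\cdot p_{1,*}\bigl(\xi_s\cup p_2^*(h\,dt)\bigr).
\end{equation}
It does not depend on $M$; see \eqref{eq:fiber} below. As in the introduction, $a_s(h)$ is the coefficient of $e(\tr(\tau)/8)$ in $F_s(h)$.

Since $\xi_s=j_s^*\kappa^*R_*\omega_S$, composing correspondences gives the following.

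\begin{prop}
\label{prop:cycle}
There is a cycle $\cZ_s\in\CH^3(\bA_1(M)\times S\times\bA_2(M))\otimes\Q$, defined over $\Qab$, such that
\[
 \cZ_{s,*}(h\,dt\otimes\omega_S)=F_s(h)\,d\tau
\]
for all cusp forms $h$ of weight two on $\Gamma_1(M)$.
\end{prop}

\subsection{The case $s=0$}
\label{ss:example}

The map $t\mapsto(\vartheta_{01}:\vartheta_{10}:\vartheta_{00})$ is a morphism $\cA_1(8)\to C$. By \eqref{eq:jacobi}, it pulls back $\alpha_C$ to a non-zero multiple of $h_0\,dt$, where
\[
 h_0=\vartheta_{00}^2\,\vartheta_{01}\,\vartheta_{10}.
\]

\begin{prop}
\label{prop:example}
We have $a_0(h_0)\neq0$.
\end{prop}

\begin{proof}
On $z=0$, the theta constants factor:
\[
 (x_1,\dots,x_6)=(b_1\vartheta_{01},\,b_2\vartheta_{01},\,b_3\vartheta_{10},\,b_4\vartheta_{10},\,b_5\vartheta_{00},\,b_6\vartheta_{00}).
\]
Here $b_k(\tau)$ is the theta constant of genus two given by the first two columns of the characteristic of $x_k$. As $\vartheta_{01}^4$ and $\vartheta_{10}^4$ are linearly independent, Lemma \ref{lem:six} and \eqref{eq:jacobi} show that
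\[
 b_1^4-b_2^4=b_3^4-b_4^4=b_5^4-b_6^4=:w .
\]
Let $U\subset\cA_2(8)$ be the open set where $w\prod b_k\neq0$. On a finite \'etale cover of $U$, the functions $(u_k,v_k)=w^{-1/4}(b_{2k-1},b_{2k})$ define a map to $B^3$. Over this cover, $\kappa\circ j_0$ is the product of this map and $\cA_1(8)\to C$, followed by $\varrho$. The pullback of $\alpha_2\otimes\alpha_2\otimes\alpha_1$ is
\[
 \Omega=\frac{b_1^2b_2b_3^2b_4b_5b_6}{w^2}\;d\log\frac{b_1}{b_2}\wedge d\log\frac{b_3}{b_4}\wedge d\log\frac{b_5}{b_6}.
\]
This form descends to $U$. It is holomorphic on $\bA_2(8)$, because the $\alpha_k$ are holomorphic on the completion of $B$.

By Lemma \ref{lem:inductive}, the restriction of $\xi_0$ to $U\times\cA_1(8)$ is a non-zero multiple of $\Omega\otimes\overline{h_0\,dt}$. The restriction maps $H^1(\bA_1(8))\to H^1(\cA_1(8))$ and $H^{3,0}(\bA_2(8))\to H^3(U,\CC)$ are injective. Hence $F_0(h_0)\,d\tau$ is a non-zero multiple of $\Omega$.

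It remains to expand $\Omega$. Put $q_k=e(\tau_{kk}/8)$, $r=e(\tau_{12}/4)$ and $\sigma=r^2+r^{-2}$. We work with power series in $q_1,q_2$ over $\CC(r)$, and write $\sim$ for equality up to a factor that is $1$ modulo $(q_1,q_2)$. From the definition,
\[
 b_1\sim b_2\sim2q_1,\qquad b_3\sim b_4\sim2q_2,\qquad
 b_5\sim2q_1q_2(r^{-1}+r),\qquad b_6\sim2q_1q_2(r^{-1}-r),
\]
\[
 \log\frac{b_1}{b_2}\sim2\sigma q_2^4,\qquad
 \log\frac{b_3}{b_4}\sim2\sigma q_1^4,\qquad
 w\sim128\,\sigma q_1^4q_2^4 .
\]
Also $d\log(b_5/b_6)\equiv4(r^{-2}-r^2)^{-1}d\log r$ modulo $(q_1,q_2)$, in the basis $d\log q_1$, $d\log q_2$, $d\log r$. Thus, up to a non-zero constant,
\[
 \Omega\sim\frac{q_1^5q_2^5\,(r^{-2}-r^2)}{\sigma^2q_1^8q_2^8}\cdot\frac{\sigma^2q_1^4q_2^4}{r^{-2}-r^2}\,d\tau=q_1q_2\,d\tau .
\]
Since $q_1q_2=e(\tr(\tau)/8)$, the proposition follows.
\end{proof}

\section{A Fourier-Jacobi coefficient}
\label{sec:FJ}

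In this section we prove Theorem \ref{thm:formula}. For a $2$-form on $\fH_1$ that is invariant under $\Gamma_1(M)$, the symbol $\int$ without a domain denotes $d_M^{-1}$ times its integral over $\cA_1(M)$.

\subsection{The Jacobi group}

Let $J\subset\Sp_6(\R)$ be the group generated by the $n_s$, by the real translations of $\tau$, and by $\SL_2(\R)$, which acts by
\[
 \smat abcd(\tau,z,t)=\Bigl(\tau-\frac{c\,z\,{}^tz}{ct+d},\ \frac z{ct+d},\ \frac{at+b}{ct+d}\Bigr).
\]
Every $\gamma\in J$ acts on $\CC^2\times\fH_1$, and moves $\tau$ to $\tau+\ell_\gamma(z,t)$ with $\ell_\gamma$ holomorphic. The translations of $\tau$ are central in $J$. With $y=\im t$, the $J$-orbit of the point $i\cdot1_3$ is given by
\begin{equation}
\label{eq:orbit}
 \im\tau=Y(z,t):=1_2+y^{-1}\im z\;{}^t\!\im z .
\end{equation}
Put $\Gamma_J=J\cap\Gamma_3(2)$.

We identify a function $u(z,t)$ with the function $u(z,t)\,e(\tr(\tau)/8)$ on $\fH_3$. This makes the trivial line bundle on $\CC^2\times\fH_1$ into a $J$-equivariant line bundle $\cL$, with invariant norm $|u|\exp(-\pi|\im z|^2/4y)$. The coefficient of $e(\tr(\tau)/8)$ in $x_1x_3$ is $4\Theta$, where
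\[
 \Theta(z,t)=\vartheta_{01}(z_1/2,t)\,\vartheta_{10}(z_2/2,t).
\]
So $\Theta$ is a section of $\cL$ that transforms under $\Gamma_J$ with weight one and a character trivial on a congruence subgroup. For $s=(\lambda,\mu)\in\Q^2\times\Q^2$, put
\begin{equation}
\label{eq:theta-s}
 \theta_s(t)=e(t\,|\lambda|^2/8)\cdot\Theta(t\lambda+\mu,t).
\end{equation}
Completing the square shows that the $\theta_s$ span the space of all series
\begin{equation}
\label{eq:theta-phi}
 \theta_\varphi(t)=\sum_{v\in\Q^2}\varphi(v)\,e(\tfrac12|v|^2t),\qquad\varphi\in\cS(\A_\fin^2),
\end{equation}
where $\cS$ denotes the space of Schwartz functions.

\begin{lem}
\label{lem:line}
Fix $t$. A holomorphic section $u$ of $\cL$ on $\CC^2\times\{t\}$ such that $n_s^*u=\chi_W(n_s)u$ for all $s\in(2\Z)^4$ is a multiple of $\Theta(\cdot,t)$.
\end{lem}

\begin{proof}
Let $s=(\lambda,\mu)\in(2\Z)^4$. From the series, $n_s$ multiplies $x_1,x_2$ by $(-1)^{\lambda_1/2}$ and $x_3,x_4$ by $(-1)^{\mu_2/2}$, and it fixes $x_5,x_6$. Hence it multiplies $x_1x_3$ by $\chi_W(n_s)$, so $u$ and $\Theta$ have the same transformation law. In each variable $z_k/2$, this is the law of a theta function of order one for the lattice $\Z+\Z t$.
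\end{proof}

\subsection{Differential forms}

We say that a form on a homogeneous space has \emph{moderate growth} if its lift to the group, and each derivative of the lift by a left invariant differential operator, is bounded by a power of the norm on the group.

Represent $\xi$ by a smooth closed $(3,1)$-form $\Xi$ on $\bA_3(8)$. By averaging, we may assume that $\gamma^*\Xi=\chi_W(\gamma)\Xi$ for $\gamma\in\Gamma_3(2)$. The pullback of $\Xi$ to $\fH_3$ has moderate growth. Indeed, a Siegel set is covered by finitely many relatively compact toroidal charts, whose coordinates are exponentials of linear forms in $Z$. So on a Siegel set, the coefficients of the finitely many $\Sp_6(\Z)$-translates of $\Xi$ are bounded, as are all their derivatives in $Z$ and $\bar Z$.

Write $\Xi\equiv d\tau\wedge\Xi'$ modulo the ideal generated by $dz_1,dz_2,dt$. Then $\Xi'$ is a $\bar\partial$-closed $(0,1)$-form. The group $J$ preserves this ideal and the class of $d\tau$ modulo it, so $\gamma^*\Xi'=\chi_W(\gamma)\Xi'$ for $\gamma\in\Gamma_J$. We claim that, up to a fixed sign which we ignore,
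\begin{equation}
\label{eq:fiber}
 F_s(h)(\tau)=\int j_s(\tau,\cdot)^*\Xi'\wedge h\,dt .
\end{equation}
To see this, resolve the indeterminacy of $j_s$ on $\bA_2(M)\times\bA_1(M)$ by blowing up in the boundary. The pushforward to $\bA_2(M)$ of the smooth form $j_s^*\Xi\wedge h\,dt$ is a closed current of type $(3,0)$. It is therefore a holomorphic form, equal to $d_MF_s(h)\,d\tau$ by \eqref{eq:F}. It is given almost everywhere by integration over the fibers. The integral in \eqref{eq:fiber} is continuous in $\tau$, since $h$ is cuspidal and $\Xi$ has moderate growth. This proves the claim.

Let $T_b$ be the translation of $\tau$ by $b\in\Sym_2(\R)$, and put
\[
 \Psi=e(-\tr(\tau)/8)\int_{\Sym_2(\R)/8\Sym_2(\Z)}e(-\tr(b)/8)\;T_b^*\Xi'\;db,
\]
where the measure has total mass one. This is a $\bar\partial$-closed $(0,1)$-form whose coefficients depend only on $(\im\tau,z,t)$. On $\fH_3$ we have $d\bar\tau_{kl}=-2i\,\bar\partial\im\tau_{kl}$. Let $\Psi_0$ be the form on $\CC^2\times\fH_1$ obtained from $\Psi$ by substituting $Y(z,t)$ for $\im\tau$, and $-2i\,\bar\partial Y_{kl}$ for $d\bar\tau_{kl}$. By the chain rule, this substitution commutes with $\bar\partial$. It commutes with $J$ because \eqref{eq:orbit} is a $J$-orbit.

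Thus $\Psi_0$ is a $\bar\partial$-closed $(0,1)$-form with values in $\cL$. It has moderate growth on $J$, and transforms by $\chi_W$ under $\Gamma_J$. If $\im\tau=1_2$, the holomorphic curve $j_s(\tau,\cdot)$ lies in the orbit \eqref{eq:orbit}, so $\Psi$ and $\Psi_0$ have the same pullback to it. Taking Fourier coefficients in \eqref{eq:fiber}, we find
\begin{equation}
\label{eq:coefficient}
 a_s(h)=\int e(t\,|\lambda|^2/8)\cdot\Psi_0|_{z=t\lambda+\mu}\wedge h\,dt .
\end{equation}

\subsection{The Cauchy-Riemann equation along the fibers}

The bundle $\cL$ is positive along $\CC^2$. This lets us remove the terms of $\Psi_0$ that involve $d\bar z$.

\begin{lem}
\label{lem:dbar}
There are a smooth section $u$ of $\cL$ and a smooth function $\phi$ on $\fH_1$ such that
\[
 \Psi_0=\bar\partial u+\Theta(z,t)\,\phi(t)\,d\bar t .
\]
Both $u$ and the last term have moderate growth and transform by $\chi_W$ under $\Gamma_J$.
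\end{lem}

\begin{proof}
For a form $v(z)\,d\bar z$ in one variable, put
\[
 Gv(z)=\frac1\pi\int_{\CC}\frac{K(z,z')}{z-z'}\,v(z')\,dA(z'),\qquad
 K(z,z')=\exp\Bigl(\frac{\pi}{8y}\bigl((z'-\bar z')^2-(z-\bar z')^2\bigr)\Bigr),
\]
where $dA$ is Lebesgue measure. The kernel $K$ is holomorphic in $z$ and $K(z,z)=1$, so $\partial(Gv)/\partial\bar z=v$. With respect to the norm of $\cL$, the size of $K(z,z')$ is $\exp(-\pi|z-z'|^2/8y)$. These properties determine $K$. Hence $G$ commutes with the isometric isomorphisms of the line bundles that cover complex affine maps of the line.

Let $G_k$ be the operator that restricts an $\cL$-valued $(0,1)$-form to the lines in the $z_k$-direction, and applies $G$ on each. The group $J$ permutes these lines by affine maps, so $G_k$ commutes with $J$. After lifting to $J$, it is a right convolution with a fixed integrable function of Gaussian decay on a plane in the unipotent radical. It therefore preserves moderate growth.

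The form $\Psi_1=\Psi_0-\bar\partial G_1\Psi_0$ has no term in $d\bar z_1$. Being $\bar\partial$-closed, it has coefficients holomorphic in $z_1$, and so $G_2\Psi_1$ is holomorphic in $z_1$. Then $\Psi_1-\bar\partial G_2\Psi_1$ is a multiple of $d\bar t$, with coefficient holomorphic in $z$. By Lemma \ref{lem:line}, this coefficient is $\Theta(z,t)\phi(t)$. Take $u=G_1\Psi_0+G_2\Psi_1$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:formula}}

The function $e(t|\lambda|^2/8)\,u(t\lambda+\mu,t)$ is invariant under a congruence subgroup and has moderate growth. By Stokes' theorem, $\bar\partial u$ contributes nothing to \eqref{eq:coefficient}. Hence
\[
 a_s(h)=\Lambda(h\,\theta_s),\qquad\text{where}\quad
 \Lambda(H)=\int\phi\,d\bar t\wedge H\,dt .
\]
The form $\phi\,d\bar t$ transforms under $\Gamma_1(2)$ with weight $-1$ and a character trivial on a congruence subgroup. So $\Lambda$ is a linear functional on the space of cusp forms of weight three and all levels, and
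\[
 \Lambda(H|\gamma)=\varepsilon(\gamma)\Lambda(H),\qquad\gamma\in\Gamma_1(2),
\]
for some character $\varepsilon$. It factors through the orthogonal projection onto the $\varepsilon$-eigenspace of $\Gamma_1(2)$.

By \eqref{eq:jacobi}, we have $h_0\theta_0=(\vartheta_{00}\vartheta_{01}\vartheta_{10})^2=4\eta^6$. Proposition \ref{prop:example} now gives $\Lambda(\eta^6)\neq0$, so $\varepsilon$ is the character of $\eta^6$. If $H$ is any cusp form in the $\varepsilon$-eigenspace, then $H/\eta^6$ is a holomorphic function on $\Gamma_1(2)\backslash\fH_1$. At each cusp, $\eta^6$ has order $\frac12$ in the local parameter $e(t/2)$, so $H/\eta^6$ has no pole and is constant. Therefore $\Lambda$ is a non-zero multiple of $\langle\cdot,\eta^6\rangle$. \qed

\section{Non-vanishing of the triple product}
\label{sec:nonvanishing}

The aim of this section is the following result.

\begin{prop}
\label{prop:triple}
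Let $f$ be a newform of weight two without complex multiplication by $E$. Then there exist $\gamma\in\GL_2(\Q)$ of positive determinant and $s\in\Q^2\times\Q^2$ such that
\[
 \langle(f|\gamma)\,\theta_s,\eta^6\rangle\neq0 .
\]
\end{prop}

\subsection{Toric periods}

Embed $E$ in $\mathrm{M}_2(\Q)$ by $a+bi\mapsto\smat ab{-b}a$, and let $\cO=\Z[i]$. Let $\pi$ be a unitary cuspidal automorphic representation of $\GL_2(\A)$ of weight two, with central character $\omega_\pi$ of finite order. Let $\pi^+\subset\pi$ be the subspace on which $e^{i\theta}\in E_\infty^\times$ acts by $e^{2i\theta}$. We call a Hecke character $\chi$ of $E$ \emph{admissible} for $\pi$ if:
\begin{itemize}
\item $\chi|_{\A^\times}=\omega_\pi^{-1}$ and $\chi_\infty(e^{i\theta})=e^{-2i\theta}$;
\item for every prime $q$ that does not split in $E$, the character $\chi_q^{-1}$ occurs in $\pi_q|_{E_q^\times}$.
\end{itemize}
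For such $\chi$ and $\phi\in\pi^+$, put
\[
 P_\chi(\phi)=\int_{E^\times\A^\times\backslash\A_E^\times}\phi(x)\chi(x)\,dx .
\]

Let $p=5$. Choose a basis of $\Z_p^2$ in which $E_p^\times$ is diagonal, and use it to define the elements $a(x)=\smat x001$ and $n(x)=\smat1x01$ of $\GL_2(\Q_p)$. Put
\[
 U=E_2^\times\times\prod_{q\neq2,p}\cO_q^\times,\qquad
 \mathcal{G}=\A_E^\times/E^\times\A^\times E_\infty^\times U .
\]
The class number of $E$ is one, and $(1+i)/(1-i)=i$ generates the torsion subgroup of $\Z_p^\times$. It follows that $x\mapsto a(x)$ is an isomorphism $1+p\Z_p\simeq\mathcal{G}$. This is the reason for taking $p=5$.

\begin{lem}
\label{lem:toric}
Suppose that $\pi$ does not have complex multiplication by $E$, and let $\chi$ be admissible for $\pi$. Then $P_{\chi\nu}$ is non-zero on $\pi^+$ for all but finitely many characters $\nu$ of $\mathcal{G}$.
\end{lem}

\begin{proof}
Choose a non-zero pure tensor $\phi\in\pi^+$ that transforms by $\chi^{-1}$ under $U$. At the non-split primes this is possible by admissibility, and at the split primes by the Kirillov model. At $p$, take the vector with Kirillov function $x\mapsto\chi(a(x))^{-1}1_{\Z_p^\times}(x)$, which transforms by $\chi^{-1}$ under $a(\Z_p^\times)$. If $\nu$ has conductor $p^k$, then up to a non-zero constant
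\begin{equation}
\label{eq:period}
 P_{\chi\nu}\bigl(\pi(n(p^{-k}))\phi\bigr)=\int_{1+p\Z_p}\phi(n(xp^{-k}))\,\nu(x)\,dx=:I(\nu).
\end{equation}
We show that $I(\nu)\neq0$ for almost all $\nu$.

The elements of $\pi^+$ are differentials on the tower of modular curves, on whose canonical model $\GL_2(\A_\fin)$ acts over $\Q$. The conditions imposed on $\phi$ are linear over $\Qbar$. So we may assume that $\phi$, and with it every translate of $\phi$, is rational over a number field $L$. We enlarge $L$ so that it contains $E$, $\mu_p$ and the values of $\chi$ on $\widehat\cO^\times$. Then $L\cap\Q(\mu_{p^\infty})=\Q(\mu_{p^m})$ for some $m\ge1$.

Fix a meromorphic differential $\phi_0$ over $L$, of some neat level, with no zero or pole at the finitely many CM points given by $\A_{E,\fin}^\times$. By Shimura's reciprocity law \cite[Theorem 6.31]{shimura}, for each $\sigma\in\Gal(\Qbar/L)$ there is $x_\sigma\in\A_{E,\fin}^\times$ such that
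\[
 \sigma\bigl(\phi(b)/\phi_0(1)\bigr)=\phi(x_\sigma b)/\phi_0(x_\sigma)
 \qquad\text{for all }b\in\GL_2(\A_\fin).
\]
The period in \eqref{eq:period} is a finite sum over a quotient of $\widehat\cO^\times$. Applying $\sigma$ to it, we see that $I(\nu)=0$ implies $I(\nu^\sigma)=0$.

Suppose that $I(\nu)=0$ and $k\ge2m$. The average of $\nu^\sigma(x)$ over $\sigma$ is $\nu(x)$ if $x\in1+p^{k-m}\Z_p$, and is zero otherwise. Moreover $\nu(1+p^{k-m}l)=\zeta^l$ for a primitive $p^m$-th root of unity $\zeta$. Averaging the equations $I(\nu^\sigma)=0$ therefore gives
\[
 \phi_\zeta(n(p^{-k}))=0,\qquad\text{where}\quad
 \phi_\zeta=\sum_{l\bmod p^m}\zeta^l\,\pi(n(lp^{-m}))\phi .
\]
The Kirillov function of $\phi_\zeta$ at $p$ is a non-zero multiple of the restriction of that of $\phi$ to one class of units modulo $p^m$. So $\phi_\zeta\neq0$.

Now suppose that $I(\nu)=0$ for infinitely many $\nu$. Then for one $\zeta$, the form $\phi_\zeta$ vanishes at $n(p^{-k})$ for infinitely many $k$. These are CM points of unbounded conductor on the identity component of a fixed modular curve. Hence $\phi_\zeta$ vanishes on this component, that is, on $\SL_2(\A)$.

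The same holds for every primitive $p^m$-th root of unity in place of $\zeta$, in the following sense. For $x_0\in\Z_p^\times$, equivariance of $P_{\chi\nu^\sigma}$ shows that the period also vanishes on $\pi(a(x_0)n(p^{-k}))\phi$, which is a multiple of $\pi(n(x_0p^{-k}))\phi$. Repeating the average with this vector shows that $\phi_{\zeta'}$ vanishes at $n(x_0p^{-k})$, where $\zeta'^{\,x_0}=\zeta$. Thus all the $\phi_{\zeta'}$ vanish on $\SL_2(\A)$, and so does their sum, which is $p^m\phi$.

Finally, $\phi$ is an eigenvector for $U$ and for $a(\Z_p^\times)$. So it vanishes wherever the determinant lies in $\Q^\times\R_{>0}\,\mathrm{N}(\widehat\cO^\times)$, which is the kernel of the quadratic character $\xi_E$ of $E/\Q$. Then $\phi\cdot(\xi_E\circ\det)=-\phi$, and $\pi\simeq\pi\otimes\xi_E$. This contradicts the hypothesis.
\end{proof}

\begin{cor}
\label{cor:toric}
Let $\pi$ be as in Lemma \ref{lem:toric}. Let $\chi_0$ be a character of $E^\times\A^\times\backslash\A_E^\times$ with $\chi_{0,\infty}(e^{i\theta})=e^{-4i\theta}$. Then there exist $\phi_1\in\pi^+$ and $\phi_2\in(\pi^\vee)^+$ such that
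\begin{equation}
\label{eq:diagonal}
 \int_{E^\times\A^\times\backslash\A_E^\times}\phi_1(x)\phi_2(x)\chi_0(x)\,dx\neq0 .
\end{equation}
\end{cor}

\begin{proof}
At a non-split prime $q$, all but finitely many characters of $E_q^\times$ with the correct restriction to $\Q_q^\times$ occur in $\pi_q$, and likewise in $\pi_q^\vee$ (\cite{tunnell}, \cite{saito}). If $E$ and $\pi$ are unramified at $q$, the unramified one occurs. The product of the groups $E_v^\times/\Q_v^\times$ over the non-split places $v$ is compact and embeds in $E^\times\A^\times\backslash\A_E^\times$, so each of its characters extends. Hence there is a character $\chi$ that is admissible for $\pi$, and such that $\chi_0\chi^{-1}$ is admissible for $\pi^\vee$.

By Lemma \ref{lem:toric}, after twisting $\chi$ by some $\nu$, we can find $\phi_1,\phi_2$ with $P_\chi(\phi_1)\,P_{\chi_0\chi^{-1}}(\phi_2)\neq0$. Replace $\phi_1$ by $\pi(x')\phi_1$ in \eqref{eq:diagonal} and integrate against $\chi(x')$. The result is this product of periods, so \eqref{eq:diagonal} holds for some $x'$.
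\end{proof}

\subsection{Binary theta series}

Identify $\Q^2$ with $E$, and let $G^+\subset\GL_2(\Q)$ be the subgroup of elements with determinant in $\mathrm{N}(E^\times)$. Through the Weil representation, $G^+$ preserves the space of series \eqref{eq:theta-phi}. It also preserves the space of cusp forms of weight three
\[
 \sum_{w\in E}\varphi'(w)\,w^2\,e(\tfrac12\mathrm{N}(w)t),\qquad\varphi'\in\cS(\A_{E,\fin}).
\]
The latter space is the sum of the theta lifts $\theta(\delta)$ of the characters $\delta$ of $E^1\backslash\A_E^1$ of the appropriate infinity type, where $E^1$ is the norm one torus. As $g$ is the theta series of $\psi^2$, and $2$ is a norm, $\eta^6(t)=g(t/4)$ lies in a single $\theta(\delta)$. Up to inversion, $\delta$ is the restriction of $\psi^2$. We fix this $\delta$.

\begin{lem}
\label{lem:span}
The $G^+$-translates of $\eta^6$ span $\theta(\delta)$.
\end{lem}

\begin{proof}
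The space $\theta(\delta)$ is a quotient of $\bigotimes_q\theta(\delta_q)$, where $\theta(\delta_q)$ is the $\delta_q$-isotypic quotient of $\cS(E_q)$. For odd $q$, this is an irreducible representation of $\SL_2(\Q_q)$. Indeed, if $q$ is inert then $\delta_q=1$ (see \cite{casselman}), and if $q$ splits then it is the principal series attached to a unitary character of infinite order. The representation $\theta(\delta_2)$ is irreducible under $\SL_2(\Q_2)$ together with the dilations by $E_2^\times$ \cite[Theorem 4.6]{jl}.

For $x\in E^\times$, the element $\smat{\mathrm{N}(x)}001$ of $G^+$ acts as dilation by $x$, up to a scalar. Since $\SL_2(\Q)$ is dense in $\SL_2(\A_\fin)$ and $E^\times$ is dense in $E_2^\times$, the $G^+$-module $\theta(\delta)$ is irreducible.
\end{proof}

\subsection{Proof of Proposition \ref{prop:triple}}

Suppose that the proposition is false. Let $\mathcal{F}$ be the span of the forms $f|\gamma$. Both $\mathcal{F}$ and the span of the $\theta_s$ are stable under $G^+$, so Lemma \ref{lem:span} gives
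\begin{equation}
\label{eq:all-zero}
 \langle h\,\theta_\varphi,H\rangle=0\qquad
 \text{for all }h\in\mathcal{F},\ \varphi\in\cS(\A_{E,\fin}),\ H\in\theta(\delta).
\end{equation}

Write $V=\mathrm{M}_2(\Q)=E\oplus E\mathbf{j}$, where $\mathbf{j}^2=1$ and $\mathbf{j}x=\bar x\mathbf{j}$. Give $V$ the quadratic form $\frac12\det(v+w\mathbf{j})=\frac12(\mathrm{N}(v)-\mathrm{N}(w))$. The group $\GL_2\times\GL_2$ acts on $V$ by the similitudes $X\mapsto g_1Xg_2^{-1}$. Consider Schwartz functions $\Phi=\Phi_\infty\otimes\Phi_\fin$ on $V(\A)$, with
\[
 \Phi_\infty(v+w\mathbf{j})=\bar w^2\,e^{-\pi(|v|^2+|w|^2)} .
\]
Let $\pi$ be the automorphic representation of $f$. By Shimizu's theorem \cite{shimizu}, the theta lift of $\pi$ to $\GL_2\times\GL_2$ is $\pi\boxtimes\pi^\vee$, up to the order of the factors. The function $\Phi_\infty$ takes the vector of weight two in $\pi_\infty$ to a non-zero vector of weight $(2,2)$; see for instance the computation in \cite[\S10.7]{ip}. (If conventions give weight $(-2,-2)$, we conjugate the identification of $V$ with $\mathrm{M}_2(\Q)$ by $\mathbf{j}$.) Hence the lifts $\vartheta(\phi,\Phi)$, for $\phi\in\pi^+$ and arbitrary $\Phi_\fin$, span $\pi^+\otimes(\pi^\vee)^+$.

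For $x\in\A_E^\times$, the pair $(x,x)$ acts on $V(\A)$ by the isometry $v+w\mathbf{j}\mapsto v+(x/\bar x)w\mathbf{j}$. The value of $\vartheta(\phi,\Phi)$ at an isometry is an integral over $\SL_2(\Q)\backslash\SL_2(\A)$, and the restriction of $\phi$ to $\SL_2(\A)$ corresponds to a form $h\in\mathcal{F}$. Take $\Phi_\fin=\varphi\otimes\bar\varphi'$, so that the theta kernel at $(x,x)$ is the product of $\theta_\varphi$ and the complex conjugate of a theta series of weight three. Let $\chi_0(x)=\delta(x/\bar x)^{\pm1}$, with the sign for which $\chi_{0,\infty}(e^{i\theta})=e^{-4i\theta}$. Interchanging the two integrations, we get the seesaw identity
\[
 \int_{E^\times\A^\times\backslash\A_E^\times}\vartheta(\phi,\Phi)(x,x)\,\chi_0(x)\,dx=\langle h\,\theta_\varphi,H\rangle
\]
for some $H\in\theta(\delta)$. By \eqref{eq:all-zero}, the integral \eqref{eq:diagonal} then vanishes for all $\phi_1$ and $\phi_2$. This contradicts Corollary \ref{cor:toric}. \qed

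\section{Galois representations and the proof of the main theorem}
\label{sec:proof}

Throughout this section, $f$ is as in Theorem \ref{thm:main} and $\rho=\rho_f\otimes\rho_g$.

\subsection{Galois representations}

\begin{lem}
\label{lem:irreducible}
If $p\nmid2N\ell$ splits in $E$, then $\rho(\Frob_p)$ has four distinct eigenvalues. The representation $\rho$ is irreducible, and is induced from $\Gal(\Qbar/E)$.
\end{lem}

\begin{proof}
Let $\alpha,\alpha'$ be the eigenvalues of $\rho_f(\Frob_p)$. They are algebraic integers whose product is $p$ times a root of unity. They are distinct, as $f$ has weight two \cite{coleman-edixhoven}. The eigenvalues of $\rho_g(\Frob_p)$ are $\varpi^2$ and $\bar\varpi^2$, where $p=\varpi\bar\varpi$. Fix a place above $\varpi$, normalized so that $p$ has valuation one. Then $\alpha\varpi^2$ and $\alpha'\varpi^2$ have valuation at least two, while $\alpha\bar\varpi^2$ and $\alpha'\bar\varpi^2$ have valuation at most one. This proves the first assertion.

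The representation $\rho_f$ is irreducible \cite{ribet}, and remains so on $\Gal(\Qbar/E)$ because $f$ does not have complex multiplication by $E$. Now $\rho$ is induced from $\rho_f\otimes\psi^2$, and we have just seen that this is not isomorphic to its conjugate. So $\rho$ is irreducible.
\end{proof}

We use the following facts about a unitary cuspidal representation $\Pi$ of $\GSp_4(\A)$ generated by a holomorphic form of weight three and level $M$. For $p\nmid M\ell$, let $Q_p$ be the monic quartic polynomial whose roots are the inverse roots of $L_p(s-\frac32,\Pi,\mathrm{spin})$.
\begin{itemize}
\item There is a four dimensional semisimple $\ell$-adic representation $\rho_\Pi$ of $\Gal(\Qbar/\Q)$ such that $\rho_\Pi(\Frob_p)$ has characteristic polynomial $Q_p$ for almost all $p$ \cite[Theorem I]{weissauer}.
\item For almost all $p$, we have $Q_p(\Frob_p)=0$ on $H^3(\Sh_M)[\Pi_\fin]$. This is the congruence relation (\cite[Chapter VII]{faltings-chai}, \cite{taylor}).
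\end{itemize}
The second statement fixes our convention for the Hecke action. The opposite convention replaces $\Pi$ by its contragredient.

\subsection{Proof of Theorem \ref{thm:main}}

Put $\omega=\omega_f\otimes\omega_S$.

\subsubsection{A cycle over $\Q$}

Choose $\gamma$ and $s$ as in Proposition \ref{prop:triple}. By Theorem \ref{thm:formula}, $F_s(f|\gamma)\neq0$. For $M$ sufficiently divisible, $t\mapsto\gamma t$ defines a morphism $\bA_1(M)\to X_1(N)$ over $\Qab$. Composing with the cycle of Proposition \ref{prop:cycle}, we get a cycle on $X_1(N)\times S\times\bA_2(M)$, defined over a cyclotomic field, that does not annihilate $\omega$. After pulling back to a higher level, we may assume that this field is $\Q(\mu_M)$.

The group $\Gal(\Q(\mu_M)/\Q)$ permutes the geometric components of $\bSh_M$ simply transitively. The conjugates of our cycle therefore lie over distinct components. Their sum is a cycle $\cZ_1$ on $X_1(N)\times S\times\bSh_M$, defined over $\Q$, with $\cZ_{1,*}\omega\neq0$.

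\subsubsection{Projection to an isotypic component}

Let $\mathcal{H}$ be the Hecke algebra of level $M$ with coefficients in $\Qbar$. It acts on $H^3(\Sh_M)$ by finite correspondences defined over $\Q$, whose closures act compatibly on $H^3(\bSh_M)$. The space $H^{3,0}(\bSh_M)$ of cusp forms injects into $H^3(\Sh_M,\CC)$, and is a semisimple $\mathcal{H}$-module. Choose $\Pi$ such that $\cZ_{1,*}\omega$ has a non-zero $\Pi_\fin$-component. Choose $e_\Pi\in\mathcal{H}$ acting on the cusp forms as the projection to this component, and put $\cZ=e_\Pi\circ\cZ_1$.

The induced map $V_f\otimes T\to H^3(\Sh_M)$ is Galois equivariant and does not annihilate $\omega$. By Lemma \ref{lem:irreducible}, it is injective. Let $\mathcal{I}\subset\mathcal{H}$ be the annihilator of the vectors of level $M$ in $\Pi_\fin$. For $b\in\mathcal{I}$, the composite of our map with $b$ is Galois equivariant and annihilates $\omega$, so it is zero, again by Lemma \ref{lem:irreducible}. As $\mathcal{H}/\mathcal{I}$ is a matrix algebra, the image of $V_f\otimes T$ lies in $H^3(\Sh_M)[\Pi_\fin]$. This proves (ii).

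\subsubsection{Identification of the lift}

By (ii) and the congruence relation, $Q_p(\rho(\Frob_p))=0$ for almost all $p$. If $p$ splits in $E$, the four eigenvalues are distinct, so $Q_p$ is the characteristic polynomial of $\rho(\Frob_p)$. By the Chebotarev density theorem, $\rho_\Pi$ and $\rho$ have isomorphic restrictions to $\Gal(\Qbar/E)$. Since $\rho$ is irreducible and induced from this subgroup, Frobenius reciprocity gives $\rho_\Pi\simeq\rho$. This proves (i).

\subsubsection{The left inverse}

Let $\cZ'$ be the transpose of the cycle obtained from $\cZ$ by applying complex conjugation to its coefficients. Let $e_f$ be the orthogonal projection of $H^3(X_1(N)\times S)$ onto $V_f\otimes T$, for the pairing $\int x\wedge\bar x'$. It is induced by a cycle over $\Q$, namely the product of a Hecke operator and the projector onto the transcendental cohomology of $S$. By Schur's lemma, $e_f\cZ'_*\cZ_*$ acts on $V_f\otimes T$ by a scalar $c'\in\Qbar$. We have
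\[
 c'\int\omega\wedge\bar\omega=\pm\int_{\bSh_M(\CC)}\cZ_*\omega\wedge\overline{\cZ_*\omega}\neq0,
\]
since $\cZ_*\omega$ is a non-zero holomorphic $3$-form. So $c'^{-1}e_f\circ\cZ'$ induces a left inverse of $\cZ_*$. This proves (iii), and completes the proof of Theorem \ref{thm:main}. \qed

\medskip

Corollary \ref{cor:elliptic} follows by composing $\cZ$ with the pullback along a modular parametrization of $A$.

\end{document}
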